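\documentclass[12pt, a4paper]{amsart}

\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{enumerate}

\newtheorem{Theorem}{Theorem}
\newtheorem{Corollary}{Corollary}
\newtheorem{Remark}{Remark}

\newcommand{\n}{\mathfrak{n}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\scal}{sc}

\begin{document}

\title{Einstein solvmanifolds and the strange formula}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For a parabolic subalgebra of a semisimple Lie algebra, the strange formula of Freudenthal and de Vries computes the trace of the Einstein derivation of its nilradical. We prove that the formula holds as an inequality for every Einstein nilradical, and that equality characterizes parabolic subalgebras. The proof gives estimates for all homogeneous spaces $M$ with $\Ric=-g$. Their sectional curvature lies between $-1.06$ and $1/2$ in every dimension. Their Cheeger constant satisfies $3h^2\geq 2\dim M-\operatorname{rk}M$, with equality exactly for the symmetric spaces of split semisimple groups. We also deduce that every nilpotent Lie algebra of dimension $n$ in characteristic zero has an ideal of class at most two and dimension greater than $2n/9$. This answers a question of Pyber for groups of order $p^n$ with $p$ large compared to $n$.
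\end{abstract}

\maketitle

\section{Introduction}

The theory of homogeneous solutions of the Einstein equation $\Ric_g=\lambda\cdot g$ depends strongly on the sign of $\lambda$ (see the survey \cite{J}). For $\lambda>0$ the space is compact, and for $\lambda=0$ it is flat (see \cite{AK}). This paper concerns the case $\lambda<0$, and we always take $\lambda=-1$.

By the theorem of B\"ohm and Lafuente \cite{BL}, such a space $M$ is a \textit{solvmanifold}, that is, a simply connected solvable Lie group with a left-invariant metric. By the work of Heber \cite{Heb} and Lauret \cite{L1, L2}, its Lie algebra can be taken of the form $\mathfrak{a}\ltimes\n$, where $\mathfrak{a}$ is abelian and the nilradical $\n$ is a \textit{nilsoliton}. This means that the Ricci operator of $\n$ equals $D-\Id$ for a derivation $D$. One calls $\n$ an \textit{Einstein nilradical}, $D$ its \textit{Einstein derivation}, and $\operatorname{rk}M:=\dim\mathfrak{a}$ the \textit{rank} of $M$.

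The model examples are the symmetric spaces of noncompact type. More generally, the nilradical of any parabolic subalgebra of a real semisimple Lie algebra is an Einstein nilradical (see \cite{T}). Clifford modules give further infinite series, such as the Damek--Ricci spaces \cite{DR} and the spaces which Alekseevsky and Lavrov \cite{AL} recently obtained from extended Poincar\'e algebras. There are also continuous families with arbitrarily many parameters (see \cite{Heb}), so a list of all Einstein nilradicals is not to be expected.

It is therefore important to know which properties all of them share, and the search for algebraic obstructions is one of the problems posed in \cite{L4}. The eigenvalues of $D$ are known to be positive and rational, with finitely many possibilities in each dimension, and $\ad D$ is nonnegative on $\Der(\n)$ (see \cite{Heb, Nik}). The curvature of any homogeneous space is bounded in terms of its Ricci curvature, but the constant depends on the dimension and is not explicit (see \cite{BLS}). For the maximum of $\scal^2/|\Ric|^2$ over nilmanifolds of dimension $n\geq7$, Lauret and Will \cite{LW} give the bounds $n/5$ and $n-1$.

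In this paper we show that the model examples are the extremal cases of an inequality valid for all Einstein nilradicals. Let $\g_0\ni D$ be any Lie algebra of derivations of $\n$ which is closed under transposition, and let $C$ be its Casimir operator, normalized as in Section 2. Our main result (see Theorem \ref{Main}) states that
\begin{equation}\label{Intro}
 C\leq D\leq 2\Id-C, \qquad 3\tr D\geq 2\dim\n+\tr C .
\end{equation}
The last inequality is an equality if and only if $\g_0\ltimes\n$ is a parabolic subalgebra of a semisimple Lie algebra. In that case it reduces to the \textit{strange formula} $24|\rho|^2=\dim\g$ of Freudenthal and de Vries \cite{FV}.

This has the following geometric consequences (see Theorem \ref{Geometry} and Corollary \ref{Pinching}). The sectional curvature of every homogeneous space with $\Ric=-g$ lies in $[-\frac{2+\sqrt5}{4},\frac12]$, whatever the dimension. Its Cheeger constant $h$ satisfies $3h^2\geq2\dim M-\operatorname{rk}M$, and equality singles out the symmetric spaces of split groups. The constant of Lauret and Will equals $n/3-O(\sqrt n)$.

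Since every complex nilpotent Lie algebra degenerates to a nilsoliton, (\ref{Intro}) also has purely algebraic consequences. Pyber asked whether there is an absolute constant $c$ such that every finite $p$-group $G$ has an abelian section of order greater than $|G|^{1/c}$ (see \cite[Problem 14.76]{Kou}). By a result of Thompson \cite{Th}, it is equivalent to ask for a subgroup of class at most two. Abelian subgroups and abelian subalgebras can be much smaller (see \cite{O, Mil}). For a group of order $p^n$, or a nilpotent Lie algebra of dimension $n$, the derived series gives a section of length about $n/\log_2n$, and we know of no earlier bound which is linear in $n$. We obtain the bound $(2n+1)/9$ for Lie algebras in characteristic zero (see Theorem \ref{Ideals}), and hence $c=9$ for groups of order $p^n$ with $p\geq p_0(n)$ (see Corollary \ref{Groups}). Our method does not settle the question for a fixed prime.

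The proof of (\ref{Intro}) attempts to complete $\g_0\ltimes\n$ to a semisimple Lie algebra by adding a second copy of $\n$. The construction is modelled on the double of Drinfeld \cite{D}, and, as in the work of Kostant \cite{K}, the failure of the Jacobi identity is a 4-form. The new point is that on a nilsoliton the norm of this form can be computed exactly (see Theorem \ref{Norm}). The inequalities express that this norm is nonnegative. In this respect the argument resembles L\"ubke's proof \cite{Lu} of the Chern class inequality for Hermite--Einstein bundles.

\section{The double $\mathfrak{d}$ of a nilsoliton}

Let $\n$ be a real nilpotent Lie algebra of dimension $n\geq1$ with a scalar product $\la\cdot,\cdot\ra$ and an orthonormal basis $(e_k)$. We write $\mu:\n\otimes\n\to\n$ for the bracket, $a_x:=\ad_x$, $a_k:=a_{e_k}$, and $E^t$ for the transpose of an operator $E$. Scalar products of tensors are sums over all ordered sets of indices. Put
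\begin{equation*}
 \omega_z(x,y):=\la[x,y],z\ra,\qquad P:=\sum_k a_k^ta_k,\qquad J:=\sum_k a_ka_k^t=\mu\mu^t .
\end{equation*}
Then $\la Px,y\ra=\tr(a_x^ta_y)$, $\la Jx,y\ra=\la\omega_x,\omega_y\ra$ and $\tr P=\tr J$. The Ricci operator of $\n$ is $\Ric=\frac14J-\frac12P$. An endomorphism $E$ acts on the bracket by
$(E\cdot\mu)(x,y):=E[x,y]-[Ex,y]-[x,Ey]$, and
\begin{equation}\label{Moment}
 \la E\cdot\mu,\mu\ra=\tr(JE)-2\tr(PE)=4\tr(\Ric E).
\end{equation}

From now on $\n$ is a nilsoliton, so $\Ric=D-\Id$ with $D\in\Der(\n)$.\footnote{An abelian algebra is a nilsoliton with $D=\Id$.} The operator $D$ is symmetric and positive definite (see \cite{Heb, L2}). By (\ref{Moment}),
\begin{equation}\label{PreEinstein}
 \tr(DE)=\tr E\quad\text{for all }E\in\Der(\n).
\end{equation}

We call a subalgebra $\g_0\subset\Der(\n)$ \textit{admissible} if it contains $D$ and is closed under transposition. For example, $\mathbb{R}D$ is admissible. Fix an admissible $\g_0$ and let $E\in\g_0$. Both $\mu$ and $\mu^t$ are $\g_0$-equivariant, so $E$ commutes with $J$. Moreover,
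\begin{equation*}
 \la PEx,y\ra=\tr\big([E,a_x]^ta_y\big)=\tr\big(a_x^t[E^t,a_y]\big)=\la Px,E^ty\ra .
\end{equation*}
Thus $E$ commutes with $P$, and hence with $D$.

Let $B_0$ be the Killing form of $\g_0$. We define
\begin{equation}\label{FormB}
 b(E,F):=\tr(EF)+\tfrac12B_0(E,F),\qquad \la E,F\ra_0:=b(E,F^t).
\end{equation}
The operator $\ad_{E^t}$ is adjoint to $\ad_E$ for the scalar product $\tr(EF^t)$. Hence $B_0(E,E^t)\geq0$, and $\la\cdot,\cdot\ra_0$ is a scalar product. Transposition is an isometry of it. Since $b$ is invariant, $\ad_{E^t}$ is adjoint to $\ad_E$ for $\la\cdot,\cdot\ra_0$ as well.

Let $(E_i)$ be an orthonormal basis of $\g_0$, so that $(E_i^t)$ is the $b$-dual basis. We put
\begin{equation}\label{Lambda}
 C:=\sum_iE_i^tE_i,\qquad \Lambda:=\tfrac12P+\tfrac14J+C .
\end{equation}
The Casimir operator $C$ commutes with $\g_0$, and the symmetric operators $P$, $J$, $D$, $C$ commute with each other. Taking $E_1$ proportional to $D$, we see that $C>0$ and $\Lambda>0$. If $\g_0$ is abelian, then $\tr C=\dim\g_0$.

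Let $\bar\n=\{\bar x\mid x\in\n\}$ be a second copy of the vector space $\n$. The \textit{double} is the space
\begin{equation*}
 \mathfrak{d}:=\bar\n\oplus\g_0\oplus\n .
\end{equation*}
We extend $b$ to a nondegenerate symmetric form on $\mathfrak{d}$ by $b(x,\bar y):=2\la x,y\ra$, where $\n$ and $\bar\n$ are isotropic and orthogonal to $\g_0$. We extend the bracket of $\g_0\ltimes\n$ to a skew-symmetric bracket on $\mathfrak{d}$ by
\begin{equation}\label{Bracket}
\begin{gathered}
 {[E,\bar x]}:=-\overline{E^tx},\qquad [\bar x,\bar y]:=-\overline{[x,y]},\\
 [x,\bar y]:=-a_y^tx-\overline{a_x^ty}+2\sum_i\la E_ix,y\ra E_i^t .
\end{gathered}
\end{equation}
These formulas make $\varphi:=b([\cdot,\cdot],\cdot)$ a 3-form. Apart from its restriction to $\g_0$, its only nonzero components, up to permutation, are
\begin{equation*}
 \varphi(x,y,\bar z)=-\varphi(\bar x,\bar y,z)=2\la[x,y],z\ra,\qquad \varphi(E,x,\bar y)=2\la Ex,y\ra .
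\end{equation*}
Both $b$ and $\varphi$ are $\g_0$-invariant, because $E$ and $E^t$ are derivations of $\n$.

For $z\in\n$ define a trilinear form $\Theta_z:=S_z+T_z+U_z$ on $\n$ by
\begin{equation}\label{STU}
\begin{aligned}
 S_z(x,y,w)&:=\la(a_z^t\cdot\mu)(x,y),w\ra,\\
 T_z(x,y,w)&:=\omega_z(a_w^tx,y)+\omega_z(x,a_w^ty),\\
 U_z(x,y,w)&:=2\sum_i\big(\la E_iz,x\ra\la E_i^tw,y\ra-\la E_iz,y\ra\la E_i^tw,x\ra\big).
\end{aligned}
\end{equation}
All three forms are skew-symmetric in $x,y$. Written out,
\begin{equation}\label{SplusT}
\begin{aligned}
 (S_z+T_z)(x,y,w)={}&\la[x,y],[z,w]\ra+\la a_z^tx,a_y^tw\ra+\la a_x^tz,a_w^ty\ra\\
 &-\la a_z^ty,a_x^tw\ra-\la a_y^tz,a_w^tx\ra .
\end{aligned}
\end{equation}

\begin{Theorem}\label{Double}
The double $\mathfrak{d}$ is a Lie algebra if and only if $\Theta_z=0$ for all $z\in\n$. In this case $\mathfrak{d}$ is semisimple, and $\g_0\ltimes\n$ is a parabolic subalgebra of $\mathfrak{d}$ with Levi factor $\g_0$ and nilradical $\n$.
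\end{Theorem}
\noindent\textit{Proof:}
Since $\varphi$ is a 3-form, the Jacobi identity is equivalent to the vanishing of the 4-form
\begin{align*}
 \Omega(u_1,u_2,u_3,u_4):={}&b([u_1,u_2],[u_3,u_4])-b([u_1,u_3],[u_2,u_4])\\
 &+b([u_1,u_4],[u_2,u_3]).
\end{align*}
This form vanishes if one argument lies in $\g_0$, because $\g_0$ acts on $\mathfrak{d}$ by derivations. It also vanishes if three arguments lie in $\n$, or three lie in $\bar\n$, because these are Lie algebras. For the remaining component, (\ref{Bracket}) gives
\begin{align*}
 b([z,w],[\bar x,\bar y])&=-2\la[z,w],[x,y]\ra,\\
 b([z,\bar x],[w,\bar y])&=2\la a_z^tx,a_y^tw\ra+2\la a_x^tz,a_w^ty\ra+4\sum_i\la E_iz,x\ra\la E_i^tw,y\ra .
\end{align*}
Comparing with (\ref{STU}) and (\ref{SplusT}), we find
\begin{equation}\label{Jacobiator}
 \Omega(z,w,\bar x,\bar y)=-2\,\Theta_z(x,y,w).
\end{equation}
This proves the first statement.

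Suppose that $\mathfrak{d}$ is a Lie algebra. The involution $\sigma$ which exchanges $x$ with $\bar x$ and $E$ with $E^t$ is an anti-automorphism preserving $b$. The form $b(u,\sigma u')$ is a scalar product, for which $\ad_{\sigma u}$ is adjoint to $\ad_u$. So the orthogonal complement of an ideal is an ideal, and $\mathfrak{d}$ is reductive. The operator $\ad_D$ is diagonalizable, and it is negative on $\bar\n$, zero on $\g_0$ and positive on $\n$. Hence the center of $\mathfrak{d}$ lies in $\g_0$, and it is zero because $\g_0$ acts faithfully on $\n$. Finally, $\g_0\ltimes\n$ is the sum of the nonnegative eigenspaces of $\ad_D$, so it is parabolic with the stated Levi factor and nilradical.
\hfill$\Box$

\section{The strange formula is an inequality}

\subsection{Computation of the norm of $\Theta$}
The tensor $\Theta$ is quadratic in the structure constants, so its squared norm is quartic. The Jacobi identity in $\n$ and the nilsoliton equation reduce it to an expression in $\Lambda$ alone.

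\begin{Theorem}\label{Norm}
For any nilsoliton $\n$, any admissible $\g_0$ and any $z\in\n$,
\begin{equation}\label{NormFormula}
 |\Theta_z|^2=8\,\la(\Lambda-\Lambda^2)z,z\ra .
\end{equation}
\end{Theorem}
\noindent\textit{Proof:}
The form $\Omega$ is $\g_0$-invariant. By (\ref{Jacobiator}), the map $z\mapsto\Theta_z\in\n\otimes\n\otimes\n^*$ is therefore $\g_0$-equivariant. So is its transpose, since $\g_0^t=\g_0$. Hence the symmetric operator of the quadratic form $|\Theta_z|^2$ commutes with $D$ and $C$, as does $\Lambda$. We may thus assume that $|z|=1$, $Dz=dz$ and $Cz=cz$. Put
\begin{equation*}
 Z:=a_z^t,\qquad \omega:=\omega_z,\qquad p:=\la Pz,z\ra,\qquad q:=\la Jz,z\ra=|\omega|^2 .
\end{equation*}
We will use the formula
\begin{equation}\label{Zmu}
 (Z\cdot\mu)(y,\cdot)=[Z,a_y]-a_{Zy}.
\end{equation}
The vectors $z$ and $E_iz$ lie in the $d$-eigenspace of $D$. Since $D>0$, the subspaces $[z,\n]$ and $[E_iz,\n]$ are orthogonal to this eigenspace. Consequently,
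\begin{equation}\label{Weights}
 ZE_iz=0,\qquad \omega(E_iz,\cdot)=0 .
\end{equation}
We now compute the six scalar products of $S_z$, $T_z$ and $U_z$.

\smallskip
\textit{The norm of $S_z$.}\footnote{This first computation is the known one which gives $\ad D\geq0$ on $\Der(\n)$ (see \cite{Heb, Nik}).}
Since $a_z\cdot\mu=0$ and $[D,a_z]=d\,a_z$, formula (\ref{Moment}) gives
\begin{equation}\label{SS}
 |S_z|^2=\la[a_z,Z]\cdot\mu,\mu\ra=4\tr\big(D[a_z,Z]\big)=4dp .
\end{equation}

\textit{The norm of $T_z$.}
We identify 2-forms with their matrices. The matrix of $T_z(\cdot,\cdot,e_k)$ is $a_k\omega+\omega a_k^t$. By the Jacobi identity, $a_k^t\omega+\omega a_k$ is the matrix of $\omega_{a_k^tz}$. The coordinates of $a_k^tz$ form the $k$-th row of $\omega$, so
\begin{equation*}
 \sum_k|a_k^t\omega+\omega a_k|^2=\sum_k\la Ja_k^tz,a_k^tz\ra=\tr(\omega^tJ\omega).
\end{equation*}
The mixed terms of $|a_k\omega+\omega a_k^t|^2$ and $|a_k^t\omega+\omega a_k|^2$ agree, because $\la a_k\omega,\omega a_k^t\ra=\la\omega a_k,a_k^t\omega\ra$. Therefore
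\begin{equation*}
 |T_z|^2=\tr(\omega^tJ\omega)+2\tr\big(\omega^t(P-J)\omega\big)=-4\tr(\omega^t\Ric\omega).
\end{equation*}
Since $D$ is a derivation, $D\omega+\omega D=d\omega$, and so $\tr(\omega^tD\omega)=dq/2$. We obtain
\begin{equation}\label{TT}
 |T_z|^2=2(2-d)q .
\end{equation}

\textit{The product of $S_z$ and $T_z$.}
As an element of $\n\otimes\n$, the matrix $a_k\omega+\omega a_k^t$ is $\sum_{r,s}\omega_{rs}(a_ke_r\otimes e_s+e_r\otimes a_ke_s)$. Using skew-symmetry and $a_ke_r=-a_re_k$, we get
\begin{equation*}
 \la S_z,T_z\ra=2\sum_{k,r,s}\omega_{rs}\la(Z\cdot\mu)(e_s,a_re_k),e_k\ra .
\end{equation*}
Now apply (\ref{Zmu}). The Killing form of $\n$ vanishes and $\sum_{r,s}\omega_{rs}[e_r,e_s]=Jz$. Hence
\begin{equation}\label{ST}
 \la S_z,T_z\ra=2\sum_{r,s}\omega_{rs}\tr\big(Z[a_s,a_r]\big)=-2\tr(Za_{Jz})=-2\la Pz,Jz\ra .
\end{equation}

\textit{The product of $S_z$ and $U_z$.}
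By (\ref{Zmu}) and (\ref{Weights}),
\begin{equation}\label{SU}
\begin{aligned}
 \la S_z,U_z\ra&=4\sum_{i,k}S_z(E_iz,E_i^te_k,e_k)=4\sum_i\tr\big([Z,a_{E_iz}]E_i^t\big)\\
 &=-4\sum_i\tr\big(Z[E_i^t,a_{E_iz}]\big)=-4\tr(Za_{Cz})=-4cp .
\end{aligned}
\end{equation}

\textit{The product of $T_z$ and $U_z$.}
By (\ref{Weights}),
\begin{equation*}
 \la T_z,U_z\ra=4\sum_{i,k}\omega(a_k^tE_iz,E_i^te_k)=-4\sum_{i,k,s}\omega_{E_iz}(e_k,e_s)\,\omega(E_i^te_k,e_s).
\end{equation*}
Since $E_i^t$ is a derivation, the skew-symmetric part of $\omega(E_i^t\cdot,\cdot)$ is $\frac12\omega_{E_iz}$. Thus
\begin{equation}\label{TU}
 \la T_z,U_z\ra=-2\sum_i\la JE_iz,E_iz\ra=-2cq .
\end{equation}

\textit{The norm of $U_z$.}
From the definition,
\begin{equation*}
 |U_z|^2=8\sum_{i,j}\la E_iz,E_jz\ra\tr(E_iE_j^t)-8\sum_{i,j}\la E_iE_jz,E_jE_iz\ra .
\end{equation*}
Since $\sum_{i,j}|E_iE_jz|^2=c^2$, the last sum equals $c^2-\frac12\sum_{k,l}|[E_k,E_l]z|^2$. Next,
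\begin{equation*}
 \sum_{k,l}\la[E_k,E_l],E_i\ra_0\,\la[E_k,E_l],E_j\ra_0=\sum_k\la[E_k^t,E_i],[E_k^t,E_j]\ra_0=B_0(E_i,E_j^t).
\end{equation*}
So $\sum_{k,l}|[E_k,E_l]z|^2=\sum_{i,j}\la E_iz,E_jz\ra B_0(E_i,E_j^t)$. By (\ref{FormB}),
\begin{equation}\label{UU}
 |U_z|^2=8\sum_{i,j}\la E_iz,E_jz\ra\la E_i,E_j\ra_0-8c^2=8c(1-c).
\end{equation}

\smallskip
It remains to add the terms. Put $N:=\frac12P+\frac14J=\Lambda-C$. The nilsoliton equation gives
\begin{equation}\label{PJ}
 P=N-(D-\Id),\qquad \tfrac12J=N+(D-\Id).
\end{equation}
Substituting this into (\ref{SS})--(\ref{TU}), we obtain
\begin{align*}
 |S_z+T_z|^2&=4dp+2(2-d)q-4\la Pz,Jz\ra=8\la(N-N^2)z,z\ra,\\
 2\la S_z+T_z,U_z\ra&=-8cp-4cq=-16c\la Nz,z\ra .
\end{align*}
Together with (\ref{UU}), these give (\ref{NormFormula}).
\hfill$\Box$

\subsection{The inequality and the case of equality}
The left-hand side of (\ref{NormFormula}) is nonnegative, and Theorem \ref{Double} tells us when it vanishes. This yields the main result.

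\begin{Theorem}\label{Main}
Let $\n$ be a nilsoliton of dimension $n$ with Einstein derivation $D$, and let $\g_0$ be admissible. Then:
\begin{enumerate}[(i)]
 \item $\frac12P+\frac14J+C\leq\Id$,
 \item $C\leq D\leq2\Id-C$,
 \item $3\tr D\geq2n+\tr C$.
\end{enumerate}
Equality holds in (iii) if and only if $\g_0\ltimes\n$ is a parabolic subalgebra of a real semisimple Lie algebra, with Levi factor $\g_0$ and nilradical $\n$.
\end{Theorem}
\noindent\textit{Proof:}
By Theorem \ref{Norm} we have $\Lambda^2\leq\Lambda$, which gives (i). Then (\ref{PJ}) gives
\begin{equation*}
 0\leq P\leq2\Id-C-D,\qquad 0\leq\tfrac12J\leq D-C,
\end{equation*}
which proves (ii). Since $\tr P=\tr J=-4\tr\Ric=4(n-\tr D)$, we have
\begin{equation*}
 \tr(\Id-\Lambda)=3\tr D-2n-\tr C .
\end{equation*}
This proves (iii). If equality holds, then $\Lambda=\Id$, so $\Theta=0$ and Theorem \ref{Double} applies.

Conversely, let $\g_0\ltimes\n$ be parabolic in a semisimple Lie algebra $\g$ with Killing form $\kappa$. As a $\g_0$-module, $\g\simeq\n^*\oplus\g_0\oplus\n$. Hence $\kappa=2b$ on $\g_0$. Choose a Cartan subalgebra of $\g_0\otimes\mathbb{C}$ and a system of positive roots which contains the roots of $\n$. The half-sum of the positive roots splits orthogonally as $\rho=\rho_0+\rho_\n$, where the summands come from $\g_0$ and $\n$. We take all norms with respect to $\kappa$.

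Since $D$ is central in $\g_0$, (\ref{PreEinstein}) says that $D$ is $b$-dual to $2\rho_\n$. Thus $\tr D=b(D,D)=8|\rho_\n|^2$. The strange formula, applied to $\g$ and to each simple ideal of $\g_0\otimes\mathbb{C}$, gives
\begin{equation*}
 24|\rho|^2=2n+\dim\g_0,\qquad 24|\rho_0|^2=\tr_\kappa B_0=\dim\g_0-\tr C .
\end{equation*}
Here the last equality is the $b$-trace of (\ref{FormB}). Subtracting, we get $3\tr D=2n+\tr C$.
\hfill$\Box$

\smallskip
Every Lie algebra has a \textit{pre-Einstein derivation}, that is, a diagonalizable derivation satisfying (\ref{PreEinstein}). It is unique up to conjugation and can be found without knowing any metric (see \cite{Nik}). The choice $\g_0=\mathbb{R}D$ therefore gives the following obstructions.

\begin{Corollary}\label{Obstruction}
The pre-Einstein derivation of an Einstein nilradical of dimension $n$ has all eigenvalues less than $2$ and trace at least $(2n+1)/3$.
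\end{Corollary}

\begin{Remark}
The spaces of \cite{AL} attain the bound (i) on the vector part of the extended Poincar\'e algebra. Take $\n=V+W$ and $\g_0=\mathbb{R}D+\mathfrak{so}(V)$, with $\dim V=k$ and $\dim W=w$. By (\ref{PreEinstein}), the Einstein derivation equals $2(w+2k)/(w+4k)$ on $V$. Each standard basis bivector $E\in\mathfrak{so}(V)$ has $\la E,E\ra_0=k+w/4$. So on $V$ we have $P=0$, $\frac14J=w/(w+4k)$ and $C=4k/(w+4k)$, and hence $\Lambda|_V=\Id$. As $k\to\infty$, the eigenvalue of $D$ on $V$ tends to $2$.
\end{Remark}

\section{Curvature and Cheeger constant}

Let $M$ be a connected homogeneous Riemannian manifold with $\Ric=-g$. We use the following consequence of \cite{BL, Heb, L1, L2}. The manifold $M$ is isometric to the simply connected Lie group of a metric Lie algebra $\mathfrak{s}=\mathfrak{a}\ltimes\n$. Here $\n$ is a nilsoliton with Ricci operator $D-\Id$, and $\mathfrak{a}\ni D$ is an abelian algebra of symmetric derivations of $\n$. The sum is orthogonal, and $\la A,A'\ra=\tr(AA')$ on $\mathfrak{a}$. The algebra $\mathfrak{s}$ is determined by $M$ up to isomorphism (see \cite{A}), and its Einstein metric is unique up to isometry and scaling (see \cite{Heb}).

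The \textit{Cheeger constant} $h$ of $M$ is the infimum, over compact smooth domains, of the ratio of the area of the boundary to the volume.

\begin{Theorem}\label{Geometry}
Let $M$ be a connected homogeneous Riemannian manifold with $\Ric=-g$, of dimension $m$ and rank $r$. Then:
\begin{enumerate}[(i)]
 \item every sectional curvature $K$ of $M$ satisfies $-\frac{2+\sqrt5}{4}\leq K\leq\frac12$,
 \item $\frac13(2m-r)\leq h^2\leq m-r$,
 \item $3h^2=2m-r$ if and only if $M$ is the symmetric space of a split real semisimple Lie group.
\end{enumerate}
\end{Theorem}
\noindent\textit{Proof:}
We take $\g_0=\mathfrak{a}$, so that $\tr C=r$ and $n=m-r$. By \cite{PS}, $h$ is the maximum of $\tr\ad_X$ over unit vectors $X\in\mathfrak{s}$. By (\ref{PreEinstein}), we have $\tr\ad_X=\la D,X\ra$, so $h^2=\tr D^2=\tr D$. Now (ii) follows from Theorem \ref{Main} and from $n-\tr D=\frac14\tr P\geq0$.

By the same theorem, $3h^2=2m-r$ if and only if $\mathfrak{s}$ is a parabolic subalgebra with Levi factor $\mathfrak{a}$. Since $\mathfrak{a}$ is abelian and diagonalizable over $\mathbb{R}$, this means that $\mathfrak{s}$ is a Borel subalgebra of a split real semisimple Lie algebra. Statement (iii) now follows from the two uniqueness results quoted above.

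To prove (i), we first rewrite Theorem \ref{Norm} in terms of $\mathfrak{s}$. Let $\hat a_z$ and $\hat\omega_z$ be defined as before, using the bracket of $\mathfrak{s}$. Let $\hat\Theta$ be the tensor $S+T$ of $\mathfrak{s}$. Formula (\ref{SplusT}) shows that $\hat\Theta_z(x,y,w)$ is skew-symmetric in each of the pairs $(z,w)$ and $(x,y)$, and symmetric under their exchange. It vanishes for $z\in\mathfrak{a}$, because then $\hat a_z^t$ is a derivation and $\hat\omega_z=0$. So it vanishes whenever one argument lies in $\mathfrak{a}$. For $z,x\in\n$ we have
\begin{equation*}
 \hat a_z^tx=a_z^tx-\sum_i\la E_iz,x\ra E_i .
\end{equation*}
In (\ref{SplusT}) the new terms contribute exactly $U_z$. Hence $\hat\Theta$ is the extension of $\Theta$ by zero. With $\hat\Lambda:=\Id_{\mathfrak{a}}\oplus\,\Lambda$, we obtain for all $z\in\mathfrak{s}$
\begin{equation}\label{Hat}
 |\hat\Theta_z|^2=8\la(\hat\Lambda-\hat\Lambda^2)z,z\ra,\qquad
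 4\la\hat\Lambda z,z\ra=|\hat a_z+\hat a_z^t|^2+|\hat\omega_z|^2 .
\end{equation}
For the second formula, write $z=A+x$ with $A\in\mathfrak{a}$, $x\in\n$. The two terms on the right are then $4|A|^2+2\la(P+C)x,x\ra$ and $\la(J+2C)x,x\ra$.

Let $(f_i)$ be any orthonormal basis of $\mathfrak{s}$, and let $\gamma_{ijk}:=\la[f_i,f_j],f_k\ra$. Put $t^2:=\gamma_{121}^2+\gamma_{122}^2$, and define vectors indexed by $k\geq3$ by
\begin{gather*}
 u_k:=\gamma_{12k},\qquad \xi_k:=\gamma_{2k1}+\gamma_{k12},\qquad \eta_k:=\gamma_{2k1}-\gamma_{k12},\\
 \alpha_k:=\gamma_{k11},\qquad \beta_k:=\gamma_{k22}.
\end{gather*}
Let $K$ be the curvature of the plane spanned by $f_1,f_2$, and put
\begin{equation*}
 \theta:=\hat\Theta_{f_1}(f_1,f_2,f_2),\qquad \ell:=\tfrac12\big(\la\hat\Lambda f_1,f_1\ra+\la\hat\Lambda f_2,f_2\ra\big).
\end{equation*}
Milnor's formula \cite[Lemma 1.1]{M}, formula (\ref{SplusT}) and the second formula in (\ref{Hat}) give, respectively,
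\begin{align*}
 -K&=t^2+\tfrac34|u|^2-\tfrac12\la u,\xi\ra-\tfrac14|\eta|^2+\la\alpha,\beta\ra,\\
 \theta&=|u|^2-\tfrac12|\xi|^2-\tfrac12|\eta|^2+2\la\alpha,\beta\ra,\\
 \ell&\geq t^2+\tfrac12|u|^2-\tfrac12\la u,\xi\ra+\tfrac14|\xi|^2+\tfrac14|\eta|^2+\tfrac12|\alpha|^2+\tfrac12|\beta|^2 .
\end{align*}
In the last line we kept only the matrix entries with at least one index in $\{1,2\}$. These formulas show that
\begin{equation}\label{Kbounds}
 -K-\tfrac12\theta=t^2+\tfrac14|u-\xi|^2\geq0,\qquad -K-\tfrac14\theta\leq\ell .
\end{equation}
Each of $\hat\Theta_{f_1}$ and $\hat\Theta_{f_2}$ has two components equal to $\pm\theta$. The first formula in (\ref{Hat}) and the concavity of $s\mapsto s-s^2$ therefore give $\theta^2\leq4\ell(1-\ell)$. By (\ref{Kbounds}),
\begin{equation*}
 K\leq\sqrt{\ell(1-\ell)}\leq\tfrac12,\qquad -K\leq\ell+\tfrac12\sqrt{\ell(1-\ell)}\leq\tfrac{2+\sqrt5}{4}.
\end{equation*}
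\hfill$\Box$

\begin{Remark}
Since $r\leq n$, statement (ii) gives $m/2\leq h^2\leq m-1$. These bounds are attained by products of hyperbolic planes and by real hyperbolic space. The bottom of the spectrum of $M$ equals $h^2/4$ (see \cite{Po}), so it satisfies the corresponding sharp bounds. We do not claim that the constants in (i) are optimal, but the hyperbolic plane shows that the lower one cannot be raised above $-1$.
\end{Remark}

\begin{Corollary}\label{Pinching}
For $n\geq3$, let $F_n$ be the maximum of $\scal^2/|\Ric|^2$ over all non-flat left-invariant metrics on nilpotent Lie groups of dimension $n$. Then
\begin{equation*}
 \tfrac13\big(n-2\sqrt{2n}\big)\leq F_n\leq\tfrac13(n-1).
\end{equation*}
\end{Corollary}
\noindent\textit{Proof:}
The nilpotent Lie brackets of norm one on $\mathbb{R}^n$ form a compact set, so the maximum is attained. A maximizing bracket is a critical point of the functional on its $GL_n$-orbit. By \cite{L2}, it is a nilsoliton after rescaling. For a nilsoliton, (\ref{PreEinstein}) gives $|\Ric|^2=-\scal=n-\tr D$, so the functional equals $n-\tr D$. The upper bound now follows from Corollary \ref{Obstruction}.

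The strictly upper triangular $k\times k$ matrices form an Einstein nilradical of dimension $n_k=k(k-1)/2$. By Theorem \ref{Geometry}(iii), the value of the functional on it is $(n_k-k+1)/3$. Choose $k$ with $n_k\leq n<n_{k+1}$ and add an abelian factor, which does not change this value. Since $n-n_k\leq k-1\leq\sqrt{2n}$, the lower bound follows.
\hfill$\Box$

\section{Nilpotent Lie algebras have large ideals of class two}

In this section $\n$ is an arbitrary nilpotent Lie algebra, with no metric. We say that a basis $(x_i)$ of $\n$ carries the \textit{weights} $v_i\geq0$ if
\begin{equation}\label{WeightCondition}
 [x_i,x_j]\in\operatorname{span}\{x_k\mid v_k\geq v_i+v_j\}\quad\text{for all }i,j .
\end{equation}
Equivalently, the subspaces $\n_t:=\operatorname{span}\{x_i\mid v_i\geq t\}$, $t\geq0$, satisfy $[\n_s,\n_t]\subset\n_{s+t}$. In particular, they are ideals. We call $(\n_t)$ a \textit{filtration}, and we call $\sum_iv_i(2-v_i)$ its \textit{value}. The value depends only on the filtration.

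We need the following consequence of the Kirwan--Ness stratification \cite{Ki, Ne} (see \cite{L3} for the case of brackets). Let $\mu\neq0$ be a Lie bracket on the Hermitian space $\mathbb{C}^n$. Then the closure of $GL_n(\mathbb{C})\cdot\mu$ contains a bracket $\mu_0\neq0$ with two properties. First, $D:=\Ric_{\mu_0}+\Id$ is a derivation of $\mu_0$.\footnote{Here $\Ric_{\mu_0}=\frac14J-\frac12P$ is computed for the underlying real algebra. It is complex linear, and by (\ref{Moment}) it is a multiple of the moment map.} Second, $\mu$ has a basis whose weights are the eigenvalues of $D$, in the sense of (\ref{WeightCondition}).

\begin{Theorem}\label{Ideals}
Let $\n$ be a nilpotent Lie algebra of dimension $n\geq1$ over a field $\Bbbk$ of characteristic zero. Then:
\begin{enumerate}[(i)]
 \item $\n$ has a filtration of value at least $(2n+1)/3$,
 \item $\n$ has an ideal $I$ with $[I,[I,I]]=0$ and $\dim I/[I,I]\geq(2n+1)/9$.
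\end{enumerate}
\end{Theorem}
\noindent\textit{Proof:}
Both statements are clear for abelian $\n$, so assume that $\n$ is not abelian.

First let $\Bbbk=\mathbb{C}$, and take $\mu_0$ and $D$ as above. Nilpotent Lie brackets form a closed set, so $\mu_0$ is a real nilsoliton of dimension $2n$. Let $v_1,\dots,v_n>0$ be the eigenvalues of $D$ on $\mathbb{C}^n$. The abelian algebra $\g_0=\mathbb{C}D$ is admissible and has real dimension two. Theorem \ref{Main} gives $6\sum v_i\geq4n+2$, and (\ref{PreEinstein}) gives $\sum v_i^2=\sum v_i$. This proves (i) over $\mathbb{C}$.

In general, it suffices to prove (i) over the field generated by the structure constants. So we may assume that the algebraic closure $\bar\Bbbk$ is contained in $\mathbb{C}$. The existence of a basis with given weights is a system of polynomial equations and one inequation over $\Bbbk$. By the Nullstellensatz, (i) holds over $\bar\Bbbk$.

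Among the filtrations of $\n\otimes\bar\Bbbk$ there is one of maximal value. Indeed, the weights carried by a given basis form a closed convex polyhedral cone, only finitely many such cones occur, and the value attains its maximum on each of them. The maximizing filtration is unique. To see this, take two of them and choose a basis adapted to both flags. This basis carries both systems of weights, and hence their average. By strict concavity of the value, the two systems coincide. The maximizing filtration is therefore Galois-invariant, and so it is defined over $\Bbbk$. This proves (i).

Let $s$ be the maximum of $\dim I/[I,I]$ over all ideals $I$ of $\n$. Take a filtration as in (i). Since $[\n_t,\n_t]\subset\n_{2t}$, every interval $[t,2t)$ with $t>0$ contains at most $s$ weights. Weights outside $(0,2)$ do not increase the value. List the others as $v_1\geq v_2\geq\dots$, so that $v_{i+s}\leq v_i/2$. The function $v(2-v)$ is nonnegative and increasing on $[0,1]$. Hence
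\begin{equation*}
 \frac{2n+1}{3}\leq\sum_{i\leq s}\sum_{j\geq0}\frac{v_i}{2^j}\Big(2-\frac{v_i}{2^j}\Big)=\sum_{i\leq s}\Big(4v_i-\frac43v_i^2\Big)\leq3s .
\end{equation*}

The last step is Thompson's argument \cite{Th}. Let $I$ be an ideal of minimal dimension with $\dim I/I'=s$, where $I':=[I,I]$. Suppose that $[I,I']\neq0$. Since $\n$ is nilpotent, there is a nonzero linear form $\zeta$ on $[I,I']$ which vanishes on $[\n,[I,I']]$. The pairing $\zeta([x,y])$ on $I\times I'$ is nonzero and $\n$-invariant. Its kernels $L\subset I$ and $R\subset I'$ are therefore ideals of $\n$, and they have the same positive codimension in $I$ and $I'$. For $x,y\in L$ and $w\in I$,
\begin{equation*}
 \zeta([w,[x,y]])=\zeta([x,[w,y]])-\zeta([y,[w,x]])=0 .
\end{equation*}
Thus $[L,L]\subset R$, and $\dim L/[L,L]\geq\dim L-\dim R=s$. This contradicts the choice of $I$ and proves (ii).
\hfill$\Box$

\begin{Corollary}\label{Groups}
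For every $n\geq1$ there is $p_0(n)$ such that, for all primes $p\geq p_0(n)$, every group of order $p^n$ has a normal subgroup of class at most two and order at least $p^{(2n+1)/9}$. In particular, it has an abelian section of order greater than $p^{n/9}$.
\end{Corollary}
\noindent\textit{Proof:}
For $p>n$, the Lazard correspondence \cite{La} identifies groups of order $p^n$ with nilpotent Lie rings of order $p^n$. It takes normal subgroups to ideals and preserves the nilpotency class. Suppose that for infinitely many $p$ there is such a Lie ring $L_p$ without an ideal of the required kind.

Fix a nonprincipal ultrafilter on this set of primes. Let $L$ be the ultraproduct of the $L_p$, and let $A$ be the ultraproduct of the rings $\mathbb{Z}/p^n\mathbb{Z}$. Then $A$ is an Artinian local ring whose residue field has characteristic zero. By Cohen's structure theorem, it contains a coefficient field $\Bbbk$. Composition series pass to the ultraproduct, so $L$ is a nilpotent Lie algebra over $A$ of length $n$. Hence $\dim_\Bbbk L=n$.

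Take the ideal $I$ given by Theorem \ref{Ideals}. Its span $AI$ is again an ideal of class at most two, and its length is at least $(2n+1)/9$. It is a finitely generated $A$-module, so it is the ultraproduct of subgroups $I_p\subset L_p$. By the theorem of \L o\'s, for almost all $p$ the subgroup $I_p$ is an ideal of class at most two and of the same length. This is a contradiction.

Finally, if a group $H$ has class at most two, then both $[H,H]$ and $H/[H,H]$ are abelian, and one of them has order at least $|H|^{1/2}$.
\hfill$\Box$

\end{document}
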